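\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remk}[thm]{Remark}
\newtheorem{constr}[thm]{Construction}
\newtheorem{terminology}[thm]{Terminology}

\numberwithin{equation}{thm}

\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}

\title{Toric Ideals of Polymatroids Are Generated in Degree at Most Three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the toric ideal of every matroid, and more generally of every discrete polymatroid, is generated by quadrics and cubics. Thus the degrees of the generators are bounded by an absolute constant, and White's conjecture on quadratic generation is reduced to degree three. The best earlier bound in terms of the rank that we know of is factorial. As a consequence, we obtain quadratic generation for the second and higher powers of every polymatroidal ideal. We also prove a conjecture of Laso\'n on partitions into $k$ bases for all $k\geq 3$.
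\end{abstract}

\maketitle

\section{Introduction}

The relations among the bases of a matroid have been studied for more than forty years; see for example \cite{Blasiak}, \cite{Bonin}, \cite{Conca}, \cite{HH02}, \cite{Kashiwabara}, \cite{Lason}, \cite{LM}, and \cite{White80}. In algebraic terms, one asks how two factorizations of the same generator of a power $I^k$ are related, where $I$ belongs to the following class of ideals.

\begin{defn}\label{polymatroidal}
Let $I$ be a monomial ideal of $P=\mathsf{k}[x_1,\dots,x_n]$ whose minimal generators $m_1,\dots,m_g$ all have the same degree $r\geq 1$. The ideal $I$ is \textit{polymatroidal} of \textit{rank} $r$ if, whenever $x^a$ and $x^b$ are minimal generators with $a_i>b_i$, there is an index $j$ with $a_j<b_j$ such that $x_jx^a/x_i$ is a minimal generator. The \textit{toric ideal} $\mathcal{T}(I)$ is the kernel of the map
\begin{displaymath}
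\mathsf{k}[y_1,\dots,y_g]\longrightarrow P,\qquad y_i\longmapsto m_i.
\end{displaymath}
\end{defn}

The exponent vectors of the minimal generators of a polymatroidal ideal are the bases of a discrete polymatroid, and the square-free case corresponds to matroids. The central problem about their toric ideals was posed by White for matroids and extended to polymatroids by Herzog and Hibi.

\begin{conj}[\cite{White80}, \cite{HH02}]\label{white}
The toric ideal of a polymatroidal ideal is generated by quadrics.
\end{conj}

A stronger form, which asks for quadrics arising from symmetric exchanges, was recently disproved by Larson \cite{Larson}; we consider only the form above. Conjecture \ref{white} is known for graphic matroids \cite{Blasiak}, matroids of rank three \cite{Kashiwabara}, sparse paving matroids \cite{Bonin}, strongly base orderable matroids \cite{LM}, and transversal polymatroids \cite{Conca}, among other classes. Much less is known for arbitrary matroids. Laso\'n and Micha{\l}ek proved the conjecture up to saturation in \cite{LM}. Normality of the base ring \cite{White77} bounds the degrees of the generators by the number of variables; see \cite[Chapter 13]{Sturmfels}. The closest result to ours is that of Laso\'n \cite{Lason}, who gave a bound depending only on the rank, of order $(r+3)!$. To our knowledge, it has remained open whether there is any bound that is independent of the matroid.

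In Theorem \ref{mainthm} we settle this problem: the toric ideal of every polymatroidal ideal is generated in degree at most three. This proves the prediction of Conjecture \ref{white} in every degree $k\geq 4$. We do not know whether cubics are ever needed, so we do not prove Conjecture \ref{white} in full. We do deduce it for $I^e$, for every polymatroidal ideal $I$ and every $e\geq 2$; see Theorem \ref{powers}.

Our argument partly resembles the method by which Basser, Diethorn, Miranda, and Stinson-Maas order the generators of powers of edge ideals in \cite[Section 3]{BDMS}. They work with formal products of generators rather than with monomials. When two formal products have a factor in common, they cancel it and use induction on the power. In the case that induction does not reach, they pass a variable through the factors by a chain of at most two exchanges. Formal products with equal values are discarded in \cite{BDMS}, whereas for us they are the object of study. In the setting of toric ideals, induction by cancelling a common base goes back to Blasiak \cite{Blasiak}, and the chains of exchanges are the augmenting paths of Edmonds \cite{Edmonds}.

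The difficulty for polymatroids is that a chain of exchanges can be long and can disturb every factor, leaving nothing to cancel. The new ingredient is Construction \ref{splice}. It cuts two bases at a given distance along a shortest chain and reconnects the pieces crosswise, without breaking the chain. By repeating it, we free one of any three factors from the chain. The same argument proves a conjecture from \cite{Lason} for three or more bases; see Corollary \ref{lason}.

The paper is organized as follows. Section 2 recalls the facts about matroids that we need. Section 3 introduces the splicing construction and proves Proposition \ref{avoid}, our main tool. Section 4 contains the proof of Theorem \ref{mainthm}. Section 5 gives applications to powers, Rees algebras, and products of polymatroidal ideals.

\section{Preliminaries}

In this section we fix notation and record three classical results on matroids, together with one standard consequence. All matroids have a finite ground set $E$. We write $\cl$ and $\rk$ for closure and rank, and we abbreviate $B\cup\{z\}$ and $B\setminus\{w\}$ to $B+z$ and $B-w$.

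\begin{defn}\label{arcs}
Let $B$ be a base of a matroid. A \textit{$B$-arc} is an ordered pair $z\to w$, with \textit{tail} $z\notin B$ and \textit{head} $w\in B$, such that $B+z-w$ is a base.
\end{defn}

For $z\notin B$, the heads of the $B$-arcs with tail $z$ are the elements other than $z$ of the unique circuit in $B+z$. Equivalently, for $w\in B$ and $z\neq w$,
\begin{align}\label{arctest}
z\to w\ \text{is a $B$-arc}\quad\iff\quad z\notin\cl(B-w).
\end{align}
The description by circuits also shows that, for every $z\in E$ and $L\subseteq E$,
\begin{align}\label{span}
\text{if $L$ contains $z$ and the heads of all $B$-arcs with tail $z$, then}\ z\in\cl(B\cap L).
\end{align}

The first result is the multiple exchange property.

\begin{thm}[\cite{Greene}, \cite{Woodall}]\label{greene}
Let $B$ and $D$ be bases of a matroid and let $X\subseteq B$. Then there is a subset $Y\subseteq D$ such that $(B\setminus X)\cup Y$ and $(D\setminus Y)\cup X$ are both bases.
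\end{thm}

The second result lets us perform several exchanges at once. It is a special case of \cite[Theorem 39.13]{Schrijver}.

\begin{lemma}\label{triangular}
Let $z_1\to w_1,\dots,z_p\to w_p$ be $B$-arcs with distinct tails and distinct heads. Suppose that $z_i\to w_j$ is not a $B$-arc whenever $i<j$. Then $(B\setminus\{w_1,\dots,w_p\})\cup\{z_1,\dots,z_p\}$ is a base.
\end{lemma}

The third is the matroid union theorem; see \cite[Chapter 42]{Schrijver}.

\begin{thm}\label{union}
Let $M_1,\dots,M_p$ be matroids on $E$. The sets $F_1\cup\dots\cup F_p$, with $F_j$ independent in $M_j$ for each $j$, are the independent sets of a matroid $M_1\vee\dots\vee M_p$.
\end{thm}

If $M_1,\dots,M_p$ have pairwise disjoint bases, then by counting elements, the bases of $M_1\vee\dots\vee M_p$ are exactly the disjoint unions of one base of each $M_j$. The arcs of this matroid are described by Edmonds' augmenting paths \cite{Edmonds}. We include the short proof.

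\begin{lemma}\label{paths}
Let $C_1,\dots,C_p$ be pairwise disjoint bases of $M_1,\dots,M_p$, respectively, and let $W$ be their union. For $x\notin W$ and $y\in W$, the following are equivalent:
\begin{itemize}
\item[(a)] $x\to y$ is a $W$-arc of $M_1\vee\dots\vee M_p$;
\item[(b)] there is a directed path from $x$ to $y$, each step of which is a $C_j$-arc of $M_j$ for some $j$.
\end{itemize}
\end{lemma}

\begin{proof}
Assume (a), and let $A\subseteq W+x$ be the set of elements that can be reached from $x$ by such paths, including $x$ itself. By \eqref{span}, the set $C_j\cap A$ spans $A$ in $M_j$. Hence $|A|=1+\sum_j\rk_{M_j}(A)$, so $A$ is dependent in $M_1\vee\dots\vee M_p$. Since $W+x-y$ is independent, we have $y\in A$.

Now assume (b), and take a shortest such path. For each $j$, its $C_j$-arcs, listed in the order in which they occur, satisfy the hypothesis of Lemma \ref{triangular}, since otherwise the path could be shortened. Replacing their heads by their tails therefore turns $C_j$ into a base of $M_j$. These new bases partition $W+x-y$, which proves (a).
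\end{proof}

\section{Splicing bases along a route}

In this section we show that a chain of exchanges through three bases can be made to avoid one of them, after the elements of the three bases are redistributed. Throughout the section, fix a matroid $M$ on $E$, a subset $U\subseteq E$ that is a disjoint union of three bases, and elements $s,t\in E$. We also fix an arbitrary set $\mathcal{F}$ of ordered pairs of elements of $E$, which we call \textit{free arcs}.

\begin{terminology}\label{routes}
A \textit{triple} is a partition of $U$ into three bases, called its \textit{blocks}. The \textit{graph} of a triple is the directed graph on $E$ formed by the free arcs and the $C$-arcs of the three blocks $C$. A \textit{route} of length $\ell$ for the triple is a directed walk
\begin{displaymath}
s=z_0\to z_1\to\dots\to z_\ell=t
\end{displaymath}
in this graph, and $z_{i-1}\to z_i$ is its \textit{step} $i$. We say that step $i$ \textit{uses} the block $C$ if it is not a free arc and $z_i\in C$. In that case step $i$ is a $C$-arc. Each step uses at most one block.
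\end{terminology}

The following construction postpones the first use of a block.

\begin{constr}\label{splice}
Fix a triple, a shortest route $z_0\to\dots\to z_\ell$ for this triple, and a block $D$. Suppose that the first step that uses $D$ is step $q+1$, where $1\leq q<\ell$.

For $i\geq 0$, let $L_i$ be the set of elements at distance at most $i$ from $s$ in the graph of the triple. Since the route is shortest, $z_i$ is at distance exactly $i$ from $s$. By \eqref{span} we have
\begin{align}\label{layers}
L_i\subseteq\cl(C\cap L_{i+1})\qquad\text{for every block $C$ and every $i\geq 0$}.
\end{align}

As there are three blocks, we may choose a block $B\neq D$ that is not used by step $q$. Set
\begin{displaymath}
X:=B\cap L_{q-1}.
\end{displaymath}
By Theorem \ref{greene} there is a subset $Y\subseteq D$ such that
\begin{displaymath}
B':=X\cup(D\setminus Y)\qquad\text{and}\qquad D':=Y\cup(B\setminus X)
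\end{displaymath}
are bases. The \textit{spliced triple} is obtained by replacing the blocks $B$ and $D$ by $B'$ and $D'$.
\end{constr}

Here is a small instance of the construction.

\begin{ex}
Let $M$ be the transversal matroid of the three sets
\begin{displaymath}
\{z_0,z_1,u_1,u_2\},\qquad\{z_1,z_2,v_1,v_2\},\qquad\{z_2,z_3,w_1,w_2\}.
\end{displaymath}
Take $s=z_0$, $t=z_3$, and $\mathcal{F}=\emptyset$, and consider the triple
\begin{displaymath}
B=\{z_1,v_1,w_1\},\qquad C=\{u_1,z_2,w_2\},\qquad D=\{u_2,v_2,z_3\}.
\end{displaymath}
Here $L_1=\{z_0,z_1,u_1,u_2,v_1\}$ and $L_2=L_1\cup\{z_2,v_2,w_2\}$. Thus $z_0\to z_1\to z_2\to z_3$ is a shortest route, and its steps use $B$, $C$, and $D$, in this order. We have $q=2$ and $X=\{z_1,v_1\}$, and we may take $Y=\{u_2,v_2\}$. This gives
\begin{displaymath}
B'=\{z_1,v_1,z_3\}\qquad\text{and}\qquad D'=\{u_2,v_2,w_1\}.
\end{displaymath}
The same walk is a route for the spliced triple. Its steps now use $B'$, $C$, and $B'$, and none uses $D'$.
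\end{ex}

Theorem \ref{greene} says nothing about the location of $Y$. The first of the next two lemmas locates it, and the second shows that the route always survives.

\begin{lemma}\label{location}
In the notation of Construction \ref{splice}, we have $Y\subseteq L_q$.
\end{lemma}

\begin{proof}
The disjoint union $X\cup((D\cap L_q)\setminus Y)$ is independent, as it is contained in $B'$. By \eqref{layers} it is also contained in $\cl(D\cap L_q)$, which has rank $|D\cap L_q|$. Therefore
\begin{displaymath}
|X|+|D\cap L_q|-|Y\cap L_q|\leq|D\cap L_q|,
\end{displaymath}
that is, $|X|\leq|Y\cap L_q|$. Since $|B'|=|D|$, we have $|X|=|Y|$, and the lemma follows.
\end{proof}

\begin{lemma}\label{survives}
In the notation of Construction \ref{splice}, the walk $z_0\to\dots\to z_\ell$ is a route for the spliced triple, and none of its first $q+1$ steps uses $D'$.
\end{lemma}

\begin{proof}
Free steps and steps that use the third block are unaffected by the splice, and they do not use $D'$. So consider a step $i$ that uses $B$ or $D$ in the original triple. If it uses $D$, then $i\geq q+1$. If it uses $B$, then $i\neq q$ by the choice of $B$, and $i\neq q+1$ because step $q+1$ uses $D$. This leaves three cases.\vspace{0.15cm}

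\noindent\textbf{Case 1:} Step $i$ uses $B$ and $i\leq q-1$. All $B$-arcs with tail $z_{i-1}$ have their heads in $B\cap L_i\subseteq X$. Thus the circuit in $B+z_{i-1}$, which contains $z_i$, is a subset of $X+z_{i-1}\subseteq B'+z_{i-1}$. Since $B'$ is independent, it follows that $z_{i-1}\notin B'$ and that this is also the circuit in $B'+z_{i-1}$. Hence step $i$ is a $B'$-arc.\vspace{0.15cm}

\noindent\textbf{Case 2:} Step $i$ uses $D$ and $i\geq q+1$. Then $z_i\notin L_q$, so $z_i\in D\setminus Y\subseteq B'$ by Lemma \ref{location}. By \eqref{layers},
\begin{displaymath}
X\subseteq L_{q-1}\subseteq\cl(D\cap L_q)\subseteq\cl(D-z_i),
\end{displaymath}
and therefore $\cl(B'-z_i)\subseteq\cl(D-z_i)$. By \eqref{arctest}, the element $z_{i-1}$ does not lie in the second of these sets. So it does not lie in the first, and step $i$ is a $B'$-arc.\vspace{0.15cm}

\noindent\textbf{Case 3:} Step $i$ uses $B$ and $i\geq q+2$. Then $z_i\notin L_{q+1}$, so $z_i\in B\setminus X\subseteq D'$. By Lemma \ref{location} and \eqref{layers},
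\begin{displaymath}
Y\subseteq L_q\subseteq\cl(B\cap L_{q+1})\subseteq\cl(B-z_i),
\end{displaymath}
and therefore $\cl(D'-z_i)\subseteq\cl(B-z_i)$. As in Case 2, it follows from \eqref{arctest} that step $i$ is a $D'$-arc.\vspace{0.15cm}

Every step thus belongs to the graph of the spliced triple, and only the steps in Case 3 use $D'$.
\end{proof}

\begin{prop}\label{avoid}
If some triple has a route, then some triple has a route that uses at most two of its blocks.
\end{prop}

\begin{proof}
Let $\ell$ be the least length of a route, taken over all triples. We may assume that $\ell\geq 1$. Choose a triple, a route of length $\ell$ for it, a block $D$, and an integer $q\leq\ell$ such that none of the first $q$ steps uses $D$, with $q$ as large as possible. Since step 1 uses at most one block, we have $q\geq 1$.

Suppose that $q<\ell$. Then step $q+1$ uses $D$, and the route is a shortest one for its triple, so Construction \ref{splice} applies. By Lemma \ref{survives}, the spliced triple has a route of length $\ell$ whose first $q+1$ steps do not use $D'$. This contradicts the choice of $q$. Hence $q=\ell$, and no step uses $D$.
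\end{proof}

Laso\'n conjectured the following statement for all $k\geq 2$ in \cite{Lason}, and proved it for $k$ large in terms of the rank.

\begin{cor}\label{lason}
Let $k\geq 3$, and let $x$ and $y$ be elements of a matroid on $E$ such that each of $E-x$ and $E-y$ can be partitioned into $k$ bases. Then there are such partitions of $E-x$ and $E-y$ that have a base in common.
\end{cor}

\begin{proof}
We may assume that $x\neq y$. Let $B_1,\dots,B_k$ be a partition of $E-x$ into bases. By Lemma \ref{paths}, there is a path from $x$ to $y$ along arcs of these bases. Apply Proposition \ref{avoid} with $U=B_1\cup B_2\cup B_3$, $s=x$, and $t=y$, taking the arcs of $B_4,\dots,B_k$ as the free arcs. We obtain a partition $C_1,C_2,D,B_4,\dots,B_k$ of $E-x$ and a path from $x$ to $y$ along arcs of the bases other than $D$. In particular, $y\notin D$. By Lemma \ref{paths} again, $(E-y)\setminus D$ is a disjoint union of $k-1$ bases.
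\end{proof}

\section{Toric ideals of polymatroids}

In this section we prove the degree bound. Throughout, $I\subseteq P=\mathsf{k}[x_1,\dots,x_n]$ is a polymatroidal ideal, and $\mathsf{k}$ is any field. As in \cite[Section 3]{BDMS}, we distinguish a product of generators from the monomial that it represents.

\begin{terminology}\label{formal}
A \textit{formal product} of length $k$ is a multiset of $k$ minimal generators of $I$, called its \textit{factors}. Its \textit{value} is the product of the factors in $P$. A \textit{$d$-move} replaces at most $d$ of the factors by equally many minimal generators with the same product.
\end{terminology}

Formal products correspond to monomials in $y_1,\dots,y_g$, and $\mathcal{T}(I)$ is spanned by the differences of formal products with the same value; see \cite[Lemma 4.1]{Sturmfels}. Consequently, if any two formal products with the same value are connected by $d$-moves, then $\mathcal{T}(I)$ is generated in degree at most $d$. To study formal products, we turn them into partitions of a matroid in the usual way.

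\begin{constr}\label{lift}
Let $u=x_1^{a_1}\cdots x_n^{a_n}$ be a monomial in $I$. Let $E$ be a set consisting of $a_i$ distinct copies of $x_i$ for each $i$, and for $F\subseteq E$ let $x_F\in P$ be the product of the elements of $F$. Call $F$ independent if $x_F$ divides a minimal generator of $I$.

The exponent vectors of the divisors of the minimal generators form a discrete polymatroid \cite[Section 2]{HH02}. This means that if $x^b$ and $x^c$ are two such divisors and $\deg x^b<\deg x^c$, then $x_ix^b$ is again such a divisor for some $i$ with $b_i<c_i$. Hence the independent sets satisfy the augmentation axiom and define a matroid $M(I,u)$ on $E$. Since $u\in I$, its bases are the sets $F$ for which $x_F$ is a minimal generator of $I$.

Every partition $(B_1,\dots,B_k)$ of $E$ into bases gives a formal product with factors $x_{B_1},\dots,x_{B_k}$ and value $u$. Every formal product with value $u$ arises in this way.
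\end{constr}

The next lemma produces the common factors that we will cancel. For use in Section 5, we allow different matroids in different positions.

\begin{lemma}\label{chain}
Let $k\geq 4$, and let $M_1,\dots,M_k$ be matroids on $E$ with $M_2=M_3=M_4$. Call an ordered partition $(B_1,\dots,B_k)$ of $E$ admissible if $B_j$ is a base of $M_j$ for each $j$. Then any two admissible partitions are joined by a sequence of admissible partitions in which consecutive terms agree in at least one position.
\end{lemma}

\begin{proof}
Let $(B_1,\dots,B_k)$ and $(A_1,\dots,A_k)$ be admissible. We use induction on $|B_1\setminus A_1|$. If this number is zero, then the two partitions agree in the first position. So assume that $B_1\neq A_1$. Call a $B_1$-arc of $M_1$ \textit{special} if its tail lies in $A_1\setminus B_1$ and its head lies in $B_1\setminus A_1$. We proceed in three steps.\vspace{0.15cm}

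\noindent\textbf{Step 1:} We find a closed walk that contains a special arc. For $y\in A_1\setminus B_1$, the circuit of $M_1$ in $B_1+y$ is not contained in the base $A_1$. Hence $y$ is the tail of a special arc.

Next let $x\in B_1\setminus A_1$. Both $E\setminus B_1$ and $E\setminus A_1$ are bases of $M_2\vee\dots\vee M_k$. The circuit of this matroid in $(E\setminus B_1)+x$ is not contained in $E\setminus A_1$, so it contains an element $y\in A_1\setminus B_1$. By Lemma \ref{paths}, there is a path from $x$ to $y$ along arcs of $B_2,\dots,B_k$.

We can therefore alternate special arcs and such paths indefinitely. Since $E$ is finite, we obtain a special arc $t\to s$ and a walk from $s$ to $t$ that consists of special arcs and arcs of $B_2,\dots,B_k$.\vspace{0.15cm}

\noindent\textbf{Step 2:} We free one block. Apply Proposition \ref{avoid} to the matroid $M_2=M_3=M_4$ and the set $U=B_2\cup B_3\cup B_4$, taking as free arcs the special arcs and the arcs of $B_5,\dots,B_k$. We obtain a partition of $U$ into bases $C_2,C_3,C_4$ and a route from $s$ to $t$ that does not use $C_4$. Set $C_j=B_j$ for $j\geq 5$. Then $(B_1,C_2,\dots,C_k)$ is admissible. Let $J=\{2,\dots,k\}\setminus\{4\}$, and define
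\begin{displaymath}
N:=\bigvee_{j\in J}M_j\qquad\text{and}\qquad W:=\bigcup_{j\in J}C_j,
\end{displaymath}
so that $W$ is a base of $N$.

Close the route by the special arc $t\to s$, and delete all special arcs from the resulting closed walk. Each remaining piece runs from some $x\in B_1\setminus A_1$ to some $y\in A_1\setminus B_1$ along arcs of the bases $C_j$ with $j\in J$. Since $x\neq y$, we have $y\in W$, and by Lemma \ref{paths} the pair $x\to y$ is a $W$-arc of $N$.\vspace{0.15cm}

\noindent\textbf{Step 3:} We perform the exchange. Let $\Gamma$ be the bipartite directed graph on $(B_1\setminus A_1)\cup(A_1\cap W)$ formed by all special arcs and all $W$-arcs of $N$ between these vertices. By Step 2, $\Gamma$ has a directed cycle. Choose a shortest one, and let $S\subseteq B_1\setminus A_1$ and $T\subseteq A_1\cap W$ be its vertices on the two sides. The only arcs of $\Gamma$ within $S\cup T$ are those of the cycle, because any other arc would give a shorter cycle. Thus Lemma \ref{triangular} applies in both $M_1$ and $N$, and it shows that
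\begin{displaymath}
B_1':=(B_1\setminus S)\cup T\qquad\text{and}\qquad W':=(W\setminus T)\cup S
\end{displaymath}
are bases of $M_1$ and $N$, respectively. Write $W'$ as a disjoint union of bases $B_j'$ of $M_j$ for $j\in J$, and set $B_4'=C_4$. In the sequence of admissible partitions
\begin{displaymath}
(B_1,B_2,\dots,B_k),\qquad(B_1,C_2,\dots,C_k),\qquad(B_1',B_2',\dots,B_k'),
\end{displaymath}
the first two terms agree in position 1 and the last two agree in position 4. Since $S\neq\emptyset$, we have $|B_1'\setminus A_1|<|B_1\setminus A_1|$, and the inductive hypothesis finishes the proof.
\end{proof}

\begin{thm}\label{mainthm}
Let $I$ be a polymatroidal ideal. Then any two formal products with the same value are connected by $3$-moves. In particular, the toric ideal $\mathcal{T}(I)$ is generated by binomials of degree at most three.
\end{thm}

\begin{proof}
Two formal products with the same value $u$ have the same length $k$, and we use induction on $k$. If $k\leq 3$, they differ by a single $3$-move.

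Let $k\geq 4$. By Construction \ref{lift}, the two formal products come from partitions of the ground set of $M(I,u)$ into $k$ bases. Apply Lemma \ref{chain} with $M_1=\dots=M_k=M(I,u)$. It joins the two formal products by a sequence of formal products with value $u$ in which consecutive terms have a factor in common. Cancelling this factor from two consecutive terms leaves two formal products of length $k-1$ with the same value. By induction they are connected by $3$-moves, and the same moves connect the two terms once the factor is restored.
\end{proof}

Applying Construction \ref{lift} to formal products of length three gives the following reduction.

\begin{cor}
Fix $r\geq 1$. Suppose that, in every matroid of rank $r$ on $3r$ elements, any two partitions into three bases are joined by a sequence of such partitions in which consecutive terms have a base in common. Then Conjecture \ref{white} holds for all polymatroidal ideals of rank $r$.
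\end{cor}

\begin{remk}
Our argument does not reach degree three. In Lemma \ref{chain}, the first block measures the progress toward the target and takes no part in the splicing. For $k=3$ only two blocks remain, and the choice of $B$ in Construction \ref{splice} is impossible when steps $q$ and $q+1$ use different blocks.
\end{remk}

\section{Powers and products of polymatroidal ideals}

In this section we give three applications of the results above. Products of polymatroidal ideals are polymatroidal by \cite[Theorem 5.3]{CH03}, so Conjecture \ref{white} applies in particular to powers. For these, the cubics of Theorem \ref{mainthm} are not needed. The deduction is a combinatorial form of Mumford's argument for Veronese embeddings \cite{Mumford}.

\begin{thm}\label{powers}
Let $I$ be a polymatroidal ideal. Then $\mathcal{T}(I^e)$ is generated by quadrics for every $e\geq 2$.
\end{thm}

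\begin{proof}
Consider two formal products for $I^e$ that have length $k\geq 2$ and the same value. We must connect them by $2$-moves. Write each factor as a product of $e$ minimal generators of $I$. Each of the two formal products then becomes a formal product of length $ke$ for $I$, whose factors are arranged in $k$ groups of size $e$.

Interchanging two factors from different groups changes only these two groups, so it is a $2$-move for $I^e$. Hence any regrouping of the $ke$ factors can be achieved by $2$-moves for $I^e$. By Theorem \ref{mainthm}, the two formal products for $I$ are connected by $3$-moves. Since $2e\geq 3$, before each such move we can regroup so that the factors to be replaced lie in two groups. The move is then a $2$-move for $I^e$. A final regrouping completes the sequence.
\end{proof}

Recall that the Rees algebra of $I=(m_1,\dots,m_g)$ is the image of the map $P[y_1,\dots,y_g]\to P[\tau]$ given by $y_i\mapsto m_i\tau$. We call the kernel of this map the \textit{Rees ideal} of $I$, and we give all $x_i$ and $y_j$ degree one.

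\begin{cor}
Let $I$ be a polymatroidal ideal. The Rees ideal of $I$ is generated in degree at most three, and the Rees ideal of $I^e$ is generated by quadrics for every $e\geq 2$.
\end{cor}

\begin{proof}
By \cite[Theorem 3.3]{HHV}, polymatroidal ideals are of fiber type; that is, the Rees ideal is generated by the toric ideal and the relations of the symmetric algebra. The latter come from the first syzygies, which are linear because polymatroidal ideals have linear quotients \cite[Lemma 1.3]{HT02}. So these relations are quadrics, and the result follows from Theorems \ref{mainthm} and \ref{powers}.
\end{proof}

Finally we consider several ideals at once. Let $I_1,\dots,I_p\subseteq P$ be polymatroidal ideals, and let $m_{i1},m_{i2},\dots$ be the minimal generators of $I_i$. Denote by $\mathcal{T}(I_1,\dots,I_p)$ the kernel of the map
\begin{displaymath}
\mathsf{k}[y_{ij}]\longrightarrow P[\tau_1,\dots,\tau_p],\qquad y_{ij}\longmapsto m_{ij}\tau_i.
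\end{displaymath}
This ideal is $\mathbb{N}^p$-graded, where the degree of $y_{ij}$ is the $i$th unit vector.

\begin{thm}\label{products}
The ideal $\mathcal{T}(I_1,\dots,I_p)$ is generated by binomials whose multidegrees $(k_1,\dots,k_p)$ satisfy
\begin{displaymath}
k_1+\dots+k_p\leq 3\qquad\text{or}\qquad\max\{k_1,\dots,k_p\}\leq 2.
\end{displaymath}
In particular, it is generated in total degree at most $\max\{3,2p\}$.
\end{thm}

\begin{proof}
The ideal is spanned by differences of two monomials with the same image. Consider such a binomial of total degree $k\geq 4$ with $k_i\geq 3$ for some $i$. It suffices to show that it lies in the ideal generated by the binomials of total degree $k-1$ in $\mathcal{T}(I_1,\dots,I_p)$.

Its two terms give two factorizations of one monomial $u\in P$. List the factors of both so that the $j$th factor is a generator of the same ideal $I_{c(j)}$ in each, with $c(2)=c(3)=c(4)=i$. The matroids $M_j=M(I_{c(j)},u)$ have a common ground set, and the two factorizations come from admissible partitions in the sense of Lemma \ref{chain}. By that lemma, the binomial is a sum of binomials in $\mathcal{T}(I_1,\dots,I_p)$, each of which is a variable times a binomial of total degree $k-1$. These last binomials lie in $\mathcal{T}(I_1,\dots,I_p)$, since this ideal is prime and contains no variable.
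\end{proof}

The last example shows that the degree bound in Theorem \ref{products} must grow linearly with $p$.

\begin{ex}
Let $p\geq 3$ and $I_i=(x_i,x_{i+1})$ for $i=1,\dots,p$, with indices taken modulo $p$. The monomials $x_i\tau_i$ and $x_{i+1}\tau_i$ are the edges of a cycle of length $2p$. Hence $\mathcal{T}(I_1,\dots,I_p)$ is generated by the single binomial $y_{11}y_{21}\cdots y_{p1}-y_{12}y_{22}\cdots y_{p2}$, which has degree $p$.
\end{ex}

\end{document}
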